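\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,theorem}
\theoremstyle{break}
\theorembodyfont{\itshape}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{dfn}[thm]{Definition}
\theorembodyfont{\upshape}
\newtheorem{rmk}[thm]{Remark}
\newcommand{\mybox}{\hspace*{\fill}\rule{2mm}{2mm}}
\newcommand{\C}{\mathbb{C}} \newcommand{\D}{\mathbb{D}}
\newcommand{\M}{\mathcal{M}} \newcommand{\K}{\mathcal{K}}
\newcommand{\J}{\mathcal{J}} \newcommand{\F}{\mathcal{F}}
\newcommand{\B}{\mathcal{B}} \newcommand{\G}{\mathcal{G}}
\newcommand{\eps}{\varepsilon}
\title{Lipschitz Rigidity of the Mandelbrot Set}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}\maketitle

\begin{abstract}
\noindent Tuning and quasi-conformal surgery provide many homeomorphisms
between subsets of the Mandelbrot set $\M$. It is shown that this
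self-similarity is never metric: a bi-Lipschitz homeomorphism between
relatively open subsets of $\partial\M$, or of the boundaries of little
Mandelbrot sets, sends every parameter $c$ to $c$ or to $\bar c$. In
particular, two little Mandelbrot sets are bi-Lipschitz equivalent only if
they are equal or mirror images. Local connectivity of $\M$ is not assumed.
\par\noindent
The proof rests on a classification of Julia sets. Two connected
subhyperbolic polynomial Julia sets, other than arcs and Jordan curves, are
locally bi-Lipschitz equivalent if and only if the polynomials are related by
an invariant algebraic curve, up to complex conjugation.
\end{abstract}

\section{Introduction}
Let $f_c(z):=z^2+c$, and denote its filled Julia set by $\K_c$. The Mandelbrot
set $\M$ consists of the parameters $c$ for which $\K_c$ is connected. A Julia
set is self-similar for an evident reason: the dynamics maps small parts of it
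conformally onto larger ones. No such mapping acts on the parameter plane, and
yet $\M$ repeats itself in several ways. Tuning maps it onto each little
Mandelbrot set \cite{dhp}. Limbs are mapped into or onto other limbs by surgery
\cite{bd,bf} and by a combinatorial construction \cite{ds}. Jung \cite{j}
obtained homeomorphisms of subsets of $\M$ onto themselves, and deduced that the
groups of non-trivial homeomorphisms of $\M$ have the cardinality of the
continuum.

How close can such a homeomorphism come to a similarity? Primitive little
Mandelbrot sets are quasi-conformal images of $\M$ \cite{ly}, and the dilatation
can be arbitrarily close to $1$ \cite{mm}. Jung's homeomorphisms are H\"older
continuous at Misiurewicz points and Lipschitz continuous at their two fixed
points. In the opposite direction, Luo \cite{luo} proved that $\partial\M$ has no
local conformal symmetry except for the identity. His argument uses the
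derivative of the symmetry at a branch point. It does not decide whether two
different parts of $\M$ can have the same shape up to a bounded distortion of
distances. We shall see that they cannot, except by reflection.

A \emph{copy} of $\M$ means $\M$ itself or a little Mandelbrot set, primitive or
satellite. A \emph{piece} of a set is a non-empty, relatively open subset. All
distances are Euclidean.

\begin{thm}[Rigidity of $\M$]\label{TM}
$1.$ Let $\M_1$ and $\M_2$ be copies of $\M$, and let $h$ be a bi-Lipschitz
homeomorphism from a piece of $\partial\M_1$ onto a piece of $\partial\M_2$. Then
$h(c)\in\{c,\bar c\}$ for every $c$ in its domain.

$2.$ If all interior components of $\M$ are hyperbolic, the same conclusion
holds for every bi-Lipschitz embedding of a piece of $\partial\M_1$ into
$\partial\M$.

$3.$ The germs of $\partial\M$ at two Misiurewicz points $a$ and $b$ are
bi-Lipschitz equivalent if and only if $b\in\{a,\bar a\}$.
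\end{thm}

Items 1 and 3 are unconditional. The mapping $h$ need not extend to the plane,
preserve an orientation, or be related to the dynamics. Item 1 is sharp on the
H\"older scale: by \cite{mm}, for every $\alpha<1$ there is a homeomorphism from
$\M$ onto a little Mandelbrot set that is $\alpha$-H\"older continuous in both
directions.

Theorem~\ref{TM} is transferred from the dynamic plane. Denote the Julia set of
a polynomial $f$ by $\J_f$, and set $\bar f(z):=\overline{f(\bar z)}$. Call $f$
and $g$ \emph{related} if there are $p,q\ge1$ and an irreducible algebraic curve
in $\C^2$, neither horizontal nor vertical, that is mapped into itself by
$(x,y)\mapsto(f^p(x),g^q(y))$.

\begin{thm}[Rigidity of Julia Sets]\label{TJ}
Let $f$ and $g$ be subhyperbolic polynomials of degrees at least $2$ with
connected Julia sets. Suppose that $\J_f$ is neither an arc nor a Jordan curve.

$1.$ Some piece of $\J_f$ is bi-Lipschitz homeomorphic to a piece of $\J_g$ if and
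only if $f$ is related to $g$ or to $\bar g$.

$2.$ For $f=f_a$ and $g=f_b$, this happens if and only if $b\in\{a,\bar a\}$.
\end{thm}

Jordan curves must be excluded, since Julia sets from the main cardioid are
bi-Lipschitz equivalent whenever their Hausdorff dimensions agree \cite{fm}.
Results of this kind were obtained for conformal mappings by Luo \cite{luo} and
by Dujardin, Favre and Gauthier \cite{dfg}, and by Ji and Xie \cite{jxl} for $C^1$
mappings that respect the measures of maximal entropy. Sullivan's rigidity
theorem \cite{su} does apply to bi-Lipschitz mappings, but only to conjugacies.
Our main task is to produce a conjugacy from a mapping that is given with no
dynamical property at all. This takes three steps:
\begin{itemize}
\item The Julia set contains an arc that is self-similar and carries a regular
Hausdorff measure. Magnifying at a typical point of this arc gives a new
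bi-Lipschitz mapping, whose Jacobian along the arc is Lipschitz continuous.
\item Branch points of a given size are dense at that scale along the arc, and
they are separated at that scale in the target. So a mapping with such a
Jacobian is determined on the arc by finitely many values.
\item Consequently the magnifications of the new mapping repeat exactly. Two
different repetitions give a conjugacy between expanding Cantor sets, which is
conformal by Sullivan's theorem and extends to an algebraic curve.
\end{itemize}
Magnification at a density point goes back, in this context, to Cooper and
Pignataro \cite{cp}. Its combination with a discrete pattern is modelled on work
of Schwartz \cite{sw}, and finiteness of conformal symmetries of Julia sets is
due to Levin \cite{le}. The construction of the algebraic curve follows Inou
\cite{in}. As in \cite{luo}, the parameter plane is reached through Tan Lei's
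similarity theorem \cite{tl} at branch points.

Section~\ref{S2} collects the known results that are needed. Theorem~\ref{TJ} is
proved in Sect.~\ref{S3} and Theorem~\ref{TM} in Sect.~\ref{S4}. Consequences for
the known homeomorphisms and for the homeomorphism groups of $\M$ are drawn in
Sect.~\ref{S5}.

\section{Background}\label{S2}
The diameter of a set $A$ is written $|A|$, and $\D(x,r)$ is an open disk. For a
disk $D$, the disks $2D$ and $\frac12D$ are concentric with it. The constants in
$\lesssim$ and $\asymp$ may depend on objects fixed before, but not on the points,
scales, subarcs or words that are varying.

\subsection{The Mandelbrot Set}
The following facts are found in \cite{dho,dhp,ha,hu,sc}.

(M1) \emph{Copies.} For a center $c_0$ of period $p$, tuning $x\mapsto c_0*x$ is a
homeomorphism from $\M$ onto a copy $\M'$, with $\partial\M'\subset\partial\M$. It
respects hyperbolic components and Misiurewicz points. Near a Misiurewicz point
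$a=c_0*x$ there is an analytic family of quadratic-like restrictions $F_c$ of
$f_c^p$, with critical value $c$, such that $c\in\M'$ if and only if the
$F_c$-orbit of $c$ does not escape. The Julia set of $F_a$ is homeomorphic to
$\K_x$. It is a dendrite, and it is an arc only for $x=-2$. For $\M'=\M$ take
$c_0=0$ and $p=1$.

(M2) \emph{Limbs.} A hyperbolic component $\Omega$ is a Jordan domain, and no point
is on the boundary of more than two of them. $\M$ is the union of
$\overline\Omega$ and of countably many disjoint continua, the limbs. Each limb
meets $\overline\Omega$ in one boundary point, and their diameters tend to $0$.
Here the part of $\M$ before the root of $\Omega$ is counted as a limb as well.
Collapsing the limbs defines a continuous retraction
$R_\Omega:\M\to\overline\Omega$. For a continuum $C\subset\partial\M$, the image
$R_\Omega(C)$ is a continuum in $\partial\Omega$, and
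\begin{equation}\label{Eret}
R_\Omega(C)\subset C\quad\mbox{unless $R_\Omega(C)$ is a single point.}
\end{equation}
Indeed, the points of $\partial\Omega$ without a limb are dense, and they have no
other preimages.

(M3) \emph{Branch Theorem.} For three distinct hyperbolic components, one of the
following holds: they lie in three different branches at a Misiurewicz point; one
of them has the other two in different limbs; or they lie in three different
limbs of a fourth component. (Apply the usual statement \cite{sc} to the three
pairs, and take the outermost of the three places where they branch off.)

(M4) \emph{Branch points.} Every piece $E$ of the boundary of a copy
$\M'=c_0*\M$ contains the boundary of a hyperbolic component. It also contains a
Misiurewicz point $a\ne c_0*(-2)$ and five continua, such that any two of them
meet exactly in $a$ and each contains a piece of $\partial\M'$.

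By tuning, it is enough to see (M4) for $\M'=\M$. Roots are dense in
$\partial\M$, so by (M2) every disk meeting $\partial\M$ contains a $p/q$-limb of
some hyperbolic component with $q\ge6$. This limb contains a Misiurewicz point
with $q$ branches, of which $q-1$ belong to the limb. Their closures are full
continua, and we take the boundaries of five of them.

\subsection{Subhyperbolic Julia Sets}
Let $F:U'\to U$ be a polynomial-like restriction of an iterate of a polynomial
$f$, of degree at least $2$, with connected filled Julia set $K$. Suppose that
every critical point of $F$ is a preperiodic point of $\partial K$ or is attracted
to an attracting cycle. Then $X:=\partial K\subset\J_f$ is called a
\emph{subhyperbolic set} of $f$. Examples are the Julia sets in Thm.~\ref{TJ} and
the Julia set of $F_a$ in (M1).

By straightening, $K$ has the topology of a subhyperbolic filled Julia set, so it
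is locally connected \cite{dho,dhp}. If $K$ has no interior, then $X$ is a
dendrite. Otherwise the interior components are Jordan domains, and the closures
of any two share at most one point. For such a component $W$, each component of
$X\setminus\partial W$ is attached to $\partial W$ at a single point. Only finitely
many interior components, and for each $W$ only finitely many components of
$X\setminus\partial W$, have diameter greater than a given $\eps>0$.

Call $X$ \emph{branched} if it is neither an arc nor a Jordan curve. Then it
contains a tripod, and the centers of tripods are dense in $X$, because they form
a backward invariant set. If $X$ is branched and $K$ has interior, there are
infinitely many interior components, and every piece of $X$ contains the boundary
of one of them.

\begin{dfn}[Admissible Arcs and Vertices]
An arc in $X$ is \emph{admissible} if $X$ is a dendrite, or if the arc lies in the
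boundary of an interior component of $K$. A point $x$ is an \emph{$r$-vertex} if
three arcs in $X\cap\overline{\D(x,r)}$, disjoint except for $x$, join it to
$\partial\D(x,r)$, and the union of two of these legs is admissible. It is a vertex
\emph{of the arc} $A$ if these two legs can be chosen in $A$.
\end{dfn}
Cutting the legs shows that an $r$-vertex is an $r'$-vertex for all $r'<r$.

\begin{lem}[Admissible Arcs]\label{Ladm}
$1.$ Two points are the endpoints of at most two admissible arcs. If there are
two, they have no further point in common.

$2.$ For every $\eps>0$, some finite set meets all admissible arcs of diameter at
least $\eps$.

$3.$ For every $r>0$ there are only finitely many $r$-vertices.

$4.$ If $X$ is branched, the vertices of an admissible arc are dense in it.
\end{lem}
\textbf{Proof:} Item 1 is clear from the description of $X$.

2. A dendrite has a finite cover by relatively open sets of diameter less than
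$\eps$ with finite boundaries; take the union of these boundaries. In the other
case, only finitely many Jordan curves have to be considered.

3. In a dendrite, each leg contains a point other than $x$ from a fixed finite set,
by item 2, and three such points determine $x$. In the other case,
$x\in\partial W$ with $|W|\ge r$, and the third leg runs in a component of
$X\setminus\partial W$ that is attached at $x$ and has diameter at least $r$.

4. Since $X$ is locally arcwise connected, an open subarc without vertices would be
open in $X$. This contradicts the density of tripods. \mybox

\subsection{Repellers and Invariant Curves}
Suppose that two branches of $f^{-p}$ map a Jordan domain onto relatively compact
subdomains with disjoint closures. Their limit set is a Cantor set $\Lambda$, and
we call $f^p:\Lambda\to\Lambda$ a \emph{horseshoe} of $f$. It is a mixing conformal
expanding repeller. Such a repeller is called linear if the logarithm of the
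modulus of its derivative is cohomologous to a locally constant function.

By Sullivan's theorem \cite{su}, \cite[Chapter~10]{pu}, a bi-Lipschitz conjugacy
between non-linear repellers extends conformally or anticonformally near each
point. By Ji and Xie \cite[Thm.~1.1]{jx}, a polynomial with an infinite linear
repeller is conjugate to a power map or, up to sign, to a Chebyshev polynomial.
The Julia set is a circle or a segment in those cases. Together this gives:

\begin{thm}[Sullivan, Ji--Xie]\label{TS}
If $\J_f$ and $\J_g$ contain tripods, then a bi-Lipschitz conjugacy between
horseshoes of $f$ and $g$ agrees near each point with a conformal or an
anticonformal mapping.
\end{thm}

We also need the quadratic case of \cite[Thm.~1.4]{gny}.

\begin{thm}[Ghioca--Nguyen--Ye]\label{TG}
Let $a,b\notin\{0,-2\}$. If an irreducible curve in $\C^2$, neither horizontal nor
vertical, contains infinitely many preperiodic points of $(f_a,f_b)$, then $a=b$.
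\end{thm}

In particular $a=b$ when $f_a$ and $f_b$ are related. For a point of the invariant
curve has a finite orbit as soon as its first coordinate is preperiodic.

\section{Bi-Lipschitz Mappings of Julia Sets}\label{S3}
The following statement contains the main part of Thm.~\ref{TJ}. It allows little
Julia sets and embeddings, as required in Sect.~\ref{S4}.

\begin{prop}[Embeddings of Subhyperbolic Sets]\label{P}
Let $X$ and $Y$ be subhyperbolic sets of the polynomials $f$ and $g$, with $X$
branched. Suppose that a bi-Lipschitz embedding of a piece of $X$ into $Y$ maps
some admissible arc onto an admissible arc. Then $f$ is related to $g$ or to
$\bar g$.
\end{prop}

\subsection{Change of Scale}
A \emph{symmetry} of $X$ is a univalent mapping $\gamma$ on a connected open set
$N$, such that $\gamma(N\cap K)=\gamma(N)\cap K$ and $f^j\circ\gamma=f^k$ for some
$j,k\ge0$. Inverses and compositions of symmetries are symmetries, on connected
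domains. Symmetries preserve $X$. They preserve admissible arcs as well, because
they preserve the interior of $K$. The next lemma is a univalent form of the
familiar conformal elevator.

\begin{lem}[Magnifying Symmetries]\label{Lel}
There is an $r_0>0$ such that for all $x\in X$ and $0<r\le r_0$ there is a symmetry
$s_{x,r}$ on $\D(x,r)$ with $|s_{x,r}'(x)|\asymp1/r$.
\end{lem}
\textbf{Proof:} The postcritical set of $F$ is finite in a neighborhood of $X$.
Cover $X$ by finitely many disks $D_i$ centered on $X$, such that $2D_i$ is
relatively compact in $U'$ and contains no postcritical point except possibly its
center. If $W$ is a component of $F^{-n}(2D_i)$, then $F^n:W\to2D_i$ is a cyclic
covering, branched at most over the center. Its degree $m$ is bounded, since an
orbit in $X$ meets each critical point at most once. For each pair $(i,m)$ that
occurs, fix one such covering $\chi_{i,m}:N_{i,m}\to2D_i$, with
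$\chi_{i,1}=\mathrm{id}$. Every covering of type $(i,m)$ factors as
$F^n=\chi_{i,m}\circ\gamma$ with a conformal isomorphism $\gamma:W\to N_{i,m}$, and
$\gamma$ is a symmetry.

Given $x$ and $n$, choose $D_i\ni F^n(x)$. We obtain a symmetry $\gamma_n$ on a
domain $W_n\ni x$, and we set $d_n:=|\gamma_n'(x)|$, so $d_0=1$. The point
$\gamma_n(x)$ lies in one of the finitely many compact sets
$\chi_{i,m}^{-1}(\overline{D_i})$. By Koebe's theorem,
$W_n\supset\D(x,\kappa/d_n)$ with a fixed $\kappa>0$. The sequence $d_n$ is
unbounded, for otherwise a disk around $x$ would belong to $K$.

Moreover there is a fixed $\kappa'>0$, such that
$F^{n+1}=F\circ\chi_{i,m}\circ\gamma_n$ maps $\D(x,\kappa'/d_n)$ into the disk
$2D_{i'}$ used at time $n+1$. So $\D(x,\kappa'/d_n)\subset W_{n+1}$, and Cauchy's
estimate gives $d_{n+1}\lesssim d_n$. For $r\le r_0:=\kappa$, take the first $n$ with
$d_{n+1}>\kappa/r$. Then $d_n\le\kappa/r$ and $d_n\gtrsim1/r$, and we restrict
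$\gamma_n$ to $\D(x,r)$. \mybox

By Koebe's distortion theorem, $s_{x,r}$ multiplies distances in
$\overline{\D(x,r/2)}$ by factors $\asymp1/r$. On this disk, $\log|s_{x,r}'|$ has a
Lipschitz constant $\lesssim1/r$. A first consequence is the separation property
known from the uniformly branching trees of \cite{bm}.

\begin{lem}[Separation of Vertices]\label{Lsep}
For $r\le r_0$, distinct $r$-vertices have distance $\gtrsim r$.
\end{lem}
\textbf{Proof:} Let $x\ne y$ be $r$-vertices with $|x-y|\le r/4$. Cut their legs at
radius $r/4$ and apply $s_{x,r}$. The images of $x$ and $y$ are distinct
$r_1$-vertices, for a fixed $r_1>0$. There are finitely many of these, so the images
have distance $\gtrsim1$. \mybox

\subsection{A Self-Similar Arc}
\begin{lem}[Self-Similar Arc]\label{Larc}
Let $X$ be branched, and let $A_*$ be an admissible arc in a piece $E$ of $X$. There
are a subarc $I\subset A_*$, a disk $D$ centered on $I$ with $I\subset\frac12D$ and
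$D\cap X\subset E$, and a number $\delta\ge1$, such that for all subarcs
$A\subset I$:

$1.$ There is a symmetry $\gamma:2D\to D$ with $\gamma(I)\subset A$ and
$|\gamma'|\asymp|A|$ on $D$.

$2.$ The $\delta$-dimensional Hausdorff measure $\mu$ satisfies
$\mu(A)\asymp|A|^\delta$.

$3.$ The interior of $A$ contains an $r$-vertex of $I$ with $r\gtrsim|A|$.
\end{lem}
\textbf{Proof:} Choose $\eps>0$ such that every $s_{x,r}$ maps subsets of
$\overline{\D(x,r/2)}$ of diameter at least $r/12$ to sets of diameter at least
$\eps$. Let $Z$ be the finite set of Lemma~\ref{Ladm}.2, and $\B$ the finite family of
admissible arcs with both endpoints in $Z$.

An \emph{image} of an arc will mean its image under a symmetry defined in a
neighborhood of it. For an arc $A$, let $\B(A)$ consist of those $B\in\B$ that have an
image in $A$. Choose a subarc $A_0\subset A_*$ for which $\B_0:=\B(A_0)$ has the least
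number of elements. Then
\begin{equation}\label{Emin}
\B(A)=\B_0\quad\mbox{for every subarc $A\subset A_0$.}
\end{equation}

Consider a subarc $A\subset A_0$, a point $x\in A$, and $r:=4|A|$. Suppose that
$r\le r_0$ and that the endpoints of $A_0$ are outside of $\D(x,r)$, and write
$s_A:=s_{x,r}$. The arc $A$ contains two disjoint subarcs of diameter at least
$r/12$. It can also be prolonged in $A_0$, at both ends, until it reaches
$\partial\D(x,r/2)$. Each of the two prolongations has diameter at least $r/4$. All
four arcs are mapped by $s_A$ to admissible arcs that meet $Z$. So there are
$B',B''\in\B$ with
\begin{equation}\label{Esand}
B'\subset s_A(A)\subset B'' ,
\end{equation}
and applying $s_A^{-1}$ shows that $B',B''\in\B_0$. In particular $\B_0$ is not empty.
By Koebe's theorem, $s_A^{-1}$ is defined on the $\eps'$-neighborhood of $s_A(A)$, with
$\eps'>0$ independent of $A$.

1. Fix $B_0\in\B_0$ and an image $I_0$ of $B_0$ in the interior of $A_0$. Each
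$B\in\B_0$ has an image in $A_0$, which contains an image of $B_0$ by (\ref{Emin}).
Hence there is a symmetry $\iota_B$, defined near $I_0$, with $\iota_B(I_0)\subset B$.
Choose $D$ centered on $I_0$, so small that $D\cap X\subset E$ and that each
$\iota_B$ maps $2D$ into the $\eps'$-neighborhood of $B$. Let
$I\subset I_0\cap\frac12D$ be an arc through the center, so short that (\ref{Esand})
applies to all of its subarcs and that $\D(x,4|I|)\subset D$ for $x\in I$. Then
$\gamma:=s_A^{-1}\circ\iota_{B'}$ maps $2D$ into $D$ and $I$ into $A$. Its derivative
has modulus $\asymp|A|$ at the center, and thus on $D$.

2. By (\ref{Emin}), each $B\in\B_0$ is mapped into $I$ by a symmetry $j_B$. Then
$\eta_A:=j_{B''}\circ s_A$ maps $A$ into $I$ and multiplies distances by factors
$\asymp1/|A|$. The subarc $\eta_A(A)$ of $I$ has diameter $\gtrsim1$, so its endpoints
have distance $\gtrsim1$. Therefore the endpoints of $A$ have distance $\gtrsim|A|$.
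It follows that every $S\subset I$ with more than one point lies in a subarc $A$ with
$|A|\lesssim|S|$.

Set $\delta:=\dim_HI$. We use the following criteria for a compact set $I$
\cite[Thms.~3.1 and 3.2]{fa}. If every small subset $S$ can be mapped into $I$ with
all distances multiplied by factors $\gtrsim1/|S|$, then $\mu(I)>0$. If $I$ can be
mapped into $I\cap\overline{\D(x,r)}$, for all $x\in I$ and small $r$, with all
distances multiplied by factors $\gtrsim r$, then $\mu(I)<\infty$. The mappings
$\eta_A$ and item 1 verify these hypotheses. Now $\gamma(I)\subset A$ gives
$\mu(A)\gtrsim|A|^\delta$, and $\eta_A(A)\subset I$ gives $\mu(A)\lesssim|A|^\delta$.

3. Fix a vertex of $I$ by Lemma~\ref{Ladm}.4, with legs in $D$, and apply the symmetry
of item 1. \mybox

\subsection{Regularization and Finiteness}
Assume the hypotheses of Prop.~\ref{P}. Fix $I$, $D$ and $\mu$ by applying
Lemma~\ref{Larc} to the given admissible arc, and denote the center of $D$ by $x_0$.

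Let $\F(L)$ be the set of $L$-bi-Lipschitz embeddings $\phi:D\cap X\to Y$ for which
$\phi(I)$ is admissible. By hypothesis it is not empty for some $L$. Each
$\phi\in\F(L)$ has a Jacobian $\rho_\phi:I\to[L^{-\delta},L^\delta]$, defined almost
everywhere by $\mu(\phi(A))=\int_A\rho_\phi\,d\mu$. Let $\F(L,H)$ consist of those
$\phi$ for which $\log\rho_\phi$ has an $H$-Lipschitz representative on $I$.

Denote the finite set of $r$-vertices of $I$ by $V_r$. For small $r$ their legs are
contained in $D$, so
\begin{equation}\label{Evert}
\mbox{every $\phi\in\F(L)$ maps $V_r$ to $(r/L)$-vertices of $Y$.}
\end{equation}

Let $\mathcal S$ be the semigroup of symmetries $\gamma:2D\to D$ with
$\gamma(I)\subset I$. They have uniformly bounded distortion on $D$. Suppose that
$\phi\in\F(L)$ and that $\gamma\in\mathcal S$ has a small image $\gamma(D)$. Let $\beta$
be the symmetry of $Y$ given by Lemma~\ref{Lel} at the point $\phi(\gamma(x_0))$, for
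the radius $2L|\gamma(D)|$. Define the \emph{magnification}
$\phi_\gamma:=\beta\circ\phi\circ\gamma$. Then $\phi_\gamma\in\F(L')$, and
\begin{equation}\label{Ejac}
\rho_{\phi_\gamma}=e^{u_\gamma}\cdot(\rho_\phi\circ\gamma),\qquad
u_\gamma:=\delta\log|\beta'\circ\phi\circ\gamma|+\delta\log|\gamma'| .
\end{equation}
By Koebe's theorem, the constant $L'$, the supremum of $|u_\gamma|$ and the Lipschitz
constant of $u_\gamma$ are bounded independently of $\gamma$.

\begin{lem}[Regularization]\label{Lreg}
Some class $\F(L',H)$ is not empty.
\end{lem}
\textbf{Proof:} Take $\phi\in\F(L)$. Parametrize $I$ by $\mu$-length, and let $x$ be a
Lebesgue point of $\rho_\phi$. Choose subarcs $A_n\ni x$ with $|A_n|\to0$, and
$\gamma_n\in\mathcal S$ with $\gamma_n(I)\subset A_n$ as in Lemma~\ref{Larc}.1. By
Lemma~\ref{Larc}.2,
\[
\int_I|\rho_\phi\circ\gamma_n-\rho_\phi(x)|\,d\mu\;\lesssim\;
\frac1{\mu(A_n)}\int_{A_n}|\rho_\phi-\rho_\phi(x)|\,d\mu\;\to\;0 .
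\]
Pass to a subsequence, such that $\phi_n:=\phi_{\gamma_n}$ converges uniformly to an
$L'$-bi-Lipschitz embedding $\psi:D\cap X\to Y$, and $u_{\gamma_n}$ converges uniformly
to a Lipschitz function $u$. By (\ref{Ejac}), $\rho_{\phi_n}\to\rho_\phi(x)e^u$ in
$L^1(\mu)$.

Let $A\subset I$ be a subarc whose endpoints are vertices of $I$, and fix a third vertex
inside of it. By (\ref{Evert}) and Lemma~\ref{Ladm}.3, the values of $\phi_n$ at these
three points are eventually constant. By Lemma~\ref{Ladm}.1, the admissible arc
$\phi_n(A)$ is eventually constant, so it equals $\psi(A)$. Thus $\psi(A)$ is admissible,
and
\[
\mu(\psi(A))=\lim\mu(\phi_n(A))=\int_A\rho_\phi(x)e^u\,d\mu .
\]
Since vertices are dense in $I$, the arc $\psi(I)$ is admissible and
$\rho_\psi=\rho_\phi(x)e^u$. \mybox

Fix a subarc $I'\subset I$ whose endpoints are vertices of $I$. The following lemma is
the place where branching is essential.

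\begin{lem}[Finiteness]\label{Lfin}
For all $L$ and $H$, the mappings in $\F(L,H)$ have only finitely many restrictions to
$I'$.
\end{lem}
\textbf{Proof:} Let $r_*$ be small; in particular, $V_{r_*}$ shall contain the endpoints
and an interior point of $I'$. By (\ref{Evert}) and Lemma~\ref{Ladm}.3, there are finitely
many restrictions to $V_{r_*}$. So it suffices to prove the following claim: if
$r\le r_*$, and $\phi_1,\phi_2\in\F(L,H)$ agree on $V_r\cap I'$, then they agree on
$V_{r/2}\cap I'$. Induction and the density of vertices will then give $\phi_1=\phi_2$ on
$I'$.

By Lemma~\ref{Ladm}.1, $\phi_1(I')=\phi_2(I')$. A point $x\in V_{r/2}\cap I'$ lies in a
subarc $A$ between two consecutive points $v,v'$ of $V_r\cap I'$. We have $|A|\lesssim r$
by Lemma~\ref{Larc}.3, and $\phi_1(A)=\phi_2(A)$. Hence the two Jacobians have the same
mean value on $A$. Each of them oscillates by $O(r)$ on $A$, so
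$|\rho_{\phi_1}-\rho_{\phi_2}|\lesssim r$ there. For the subarc $[v,x]$ this gives
\[
\bigl|\mu(\phi_1([v,x]))-\mu(\phi_2([v,x]))\bigr|\;\lesssim\;r\,\mu(A)\;\lesssim\;
r^{1+\delta}.
\]
The two images are initial parts of the same arc. So the left hand side is the measure of
the subarc of $\phi_1(I)$ between $\phi_1(x)$ and $\phi_2(x)$. By Lemma~\ref{Larc}.2, and
since $\phi_1$ is bi-Lipschitz, this measure is $\gtrsim|\phi_1(x)-\phi_2(x)|^\delta$.
Therefore
\[
|\phi_1(x)-\phi_2(x)|\lesssim r^{1+1/\delta}.
\]
Both points are $(r/2L)$-vertices of $Y$. If they were distinct, their distance would be
$\gtrsim r$ by Lemma~\ref{Lsep}. The constants do not depend on $r_*$, so this is
impossible when $r_*$ is small enough. \mybox

\subsection{Construction of a Conjugacy}
\begin{lem}[Conjugate Horseshoes]\label{Lhs}
Some horseshoe of $f$ is bi-Lipschitz conjugate to a horseshoe of $g$.
\end{lem}
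\textbf{Proof:} Take $\psi$ from Lemma~\ref{Lreg}. Choose $\gamma_1,\gamma_2\in\mathcal S$
mapping $I$ to disjoint subarcs of $I'$. For a word $w$ in the letters $1$ and $2$, let
$\gamma_w$ be the corresponding composition, so that
$\gamma_{wv}=\gamma_w\circ\gamma_v$. By the Schwarz lemma, $|\gamma_w(D)|\to0$ as the length
of $w$ increases. So the magnification $\psi_w=\beta_w\circ\psi\circ\gamma_w$ is defined for
all long words. By (\ref{Ejac}), these magnifications belong to a single class
$\F(L,H)$. By Lemma~\ref{Lfin}, the sets
\[
S(w):=\{\,\psi_{wv}|_{I'}\;:\;\mbox{$v$ is a word, possibly empty}\,\}
\]
are finite. Choose $w$ such that $S(w)$ has the least number of elements. Then
$S(w1)=S(w2)=S(w)$, and these sets contain $\theta:=\psi_w|_{I'}$. So for $i=1,2$ there is a
word $v_i$ beginning with $i$, such that $\psi_{wv_i}=\theta$ on $I'$. Set
$\alpha_i:=\gamma_{v_i}$ and $\tau_i:=\beta_w\circ\beta_{wv_i}^{-1}$. Then $\tau_i$ is a
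symmetry of $Y$ defined near $\theta(I')$, the arcs $\alpha_1(I')$ and $\alpha_2(I')$ are
disjoint subarcs of $I'$, and
\begin{equation}\label{Econ}
\theta\circ\alpha_i=\tau_i\circ\theta\quad\mbox{on }I' .
\end{equation}

It remains to replace the symmetries with inverse branches of the polynomials. Since
$\theta$ is $L$-bi-Lipschitz, (\ref{Econ}) gives
$|\tau_v'(\theta(x))|\le L^2|\alpha_v'(x)|$ for all $x\in I'$ and all compositions
$\alpha_v$, $\tau_v$. Replace $\alpha_1,\alpha_2$ with $(\alpha_1\circ\alpha_2)^n$,
$(\alpha_2\circ\alpha_1)^n$ for a large $n$, and do the same with $\tau_1,\tau_2$. Now
$|\alpha_i'|<1/2$ on a thin neighborhood of $I'$, which is mapped into itself, and the same
holds for $\tau_i$ near $\theta(I')$. Long compositions map these neighborhoods to sets of
small diameter.

If $f^j\circ\gamma=f^k$, the Green function of $f$ satisfies
$G_f\circ\gamma=(\deg f)^{k-j}G_f$. So the difference $j-k$ is determined by the symmetry
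$\gamma$, and it is additive under composition. By our choice of the new mappings, there are
integers $p$, $q$ and a large $k$ with
\[
f^{k+p}\circ\alpha_i=f^k\quad\mbox{and}\quad g^{k+q}\circ\tau_i=g^k\qquad(i=1,2).
\]
The iterates of $\alpha_i$ converge to a point of $\J_f$, near which $G_f$ does not vanish
identically. Hence $p>0$, and likewise $q>0$.

The limit set of $\alpha_1,\alpha_2$ is a Cantor set in $I'$. Choose a point $x$ in it, such
that $x$ is not critical for $f^k$ and $\theta(x)$ is not critical for $g^k$. Take small
disks $\Delta\ni x$ and $\Delta'\ni\theta(x)$, such that $f^k$ and $g^k$ are univalent near
their closures. Let $v$ be a long word with $x\in\alpha_v(I')$, and let $\ell$ be the length
of $v1$. Then $\alpha_{v1},\alpha_{v2}$ map $\overline\Delta$ into $\Delta$, and
$\tau_{v1},\tau_{v2}$ map $\overline{\Delta'}$ into $\Delta'$. Conjugating by $f^k$ and by
$g^k$ turns them into two distinct branches of $f^{-p\ell}$ and of $g^{-q\ell}$,
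respectively. Distinct branches have disjoint images, also on a slightly larger domain. So we
have two horseshoes, and by (\ref{Econ}), $g^k\circ\theta\circ(f^k|_\Delta)^{-1}$ is a
bi-Lipschitz conjugacy between them. \mybox

\subsection{The Invariant Curve}
The next lemma adapts the method of \cite{in}; see also \cite{dfg}.

\begin{lem}[Algebraic Extension]\label{Lalg}
Let $\sigma$ be univalent on a disk that contains two distinct repelling fixed points
$x_1,x_2$ of $f^p$. If $\sigma\circ f^p=g^q\circ\sigma$ near both of them, then $f$ and $g$ are
related.
\end{lem}
\textbf{Proof:} The germs of irreducible analytic curves in $\C^2$ form a one-dimensional
complex manifold, with charts given by local normalizations. Let $\Gamma$ be its component
containing the germs of the graph of $\sigma$. This is a Riemann surface with two non-constant
holomorphic coordinate functions $\pi_1,\pi_2$.

The finite mapping $(f^p,g^q)$ acts holomorphically on germs, with finite fibers. It fixes the
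germs of the graph over $x_1$ and $x_2$. So it defines a holomorphic mapping
$P:\Gamma\to\Gamma$ with finite fibers and with two repelling fixed points, such that
\[
\pi_1\circ P=f^p\circ\pi_1,\qquad\pi_2\circ P=g^q\circ\pi_2 .
\]
The surface $\Gamma$ is not hyperbolic, by the Schwarz lemma, and it is not compact. Thus it is
$\C$ or $\C\setminus\{0\}$. By Picard's theorem $P$ is a polynomial or a monomial mapping. Its
degree is at least $2$, since a M\"obius transformation cannot have two repelling fixed points.
So each puncture of $\Gamma$ is a superattracting fixed point of $P^2$.

Let $\zeta$ be a B\"ottcher coordinate at a puncture, and consider $u:=G_f\circ\pi_1\ge0$. Since
$u\circ P=(\deg f)^pu$, this function takes the same value at any two points that are
identified by an iterate of $P$. By continuity, $u$ depends only on $|\zeta|$. Being
subharmonic, it is a convex function of $\log|\zeta|$. So it is bounded near the puncture, or it
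tends to $\infty$ there, and the same is true of $\pi_1$. Hence $\pi_1$ is a rational function,
and likewise $\pi_2$. The closure of $(\pi_1,\pi_2)(\Gamma)$ is the required curve. \mybox

\textbf{Proof of Prop.~\ref{P}:} Both $\J_f$ and $\J_g$ contain tripods. By Thm.~\ref{TS}, the
conjugacy of Lemma~\ref{Lhs} agrees near some point with a conformal or anticonformal mapping
$\sigma$ of a disk. In the second case, replace $g$ with $\bar g$ and $\sigma$ with its complex
conjugate. Choose two periodic points of the horseshoe in this disk, and pass to an iterate
fixing both. Near each of them, the conjugacy equation for $\sigma$ holds on a perfect set, so it
holds in a neighborhood. Now Lemma~\ref{Lalg} applies. \mybox

\textbf{Proof of Thm.~\ref{TJ}:} 1. Let $\phi$ be a bi-Lipschitz homeomorphism between pieces. If
the filled Julia set of $f$ has interior, the domain of $\phi$ contains the boundary of an interior
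component. Its image is a Jordan curve in $\J_g$, which must bound an interior component for $g$.
Otherwise $\J_f$ is a dendrite. Then a piece of $\J_g$ contains a tripod and no Jordan curve, so
$\J_g$ is a dendrite as well. In both cases Prop.~\ref{P} applies.

Conversely, suppose that $f$ and $g$ are related. Then $(f^p,g^q)$ lifts to a self-map $P$ of the
compact normalization of the invariant curve. The two projections are finite branched coverings
that semi-conjugate $P$ to $f^p$ and to $g^q$. So $\pi_1^{-1}(\J_f)$ and $\pi_2^{-1}(\J_g)$ both equal
the Julia set of $P$. At a point of this set where neither projection is critical,
$\pi_2\circ\pi_1^{-1}$ is a conformal mapping between pieces. For $\bar g$, compose it with the
reflection.

2. Both Julia sets contain tripods, so $a,b\notin\{0,-2\}$. The claim follows from item 1 and
Thm.~\ref{TG}. \mybox

\section{Transfer to the Parameter Plane}\label{S4}
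A bi-Lipschitz mapping between neighborhoods of Misiurewicz points can be magnified to a mapping of
Julia sets. After proving this, we show that a dense set of Misiurewicz points is indeed mapped to
Misiurewicz points.

\subsection{Magnification at Misiurewicz Points}
\begin{prop}[Germs at Misiurewicz Points]\label{Pgerm}
Let $a\ne c_0*(-2)$ be a Misiurewicz point in the copy $\M'=c_0*\M$. Let $h$ be a bi-Lipschitz
embedding of a neighborhood of $a$ in $\partial\M'$ into $\M$, such that $b:=h(a)$ is a Misiurewicz
point. Then $b\in\{a,\bar a\}$.
\end{prop}
\textbf{Proof:} We recall Tan Lei's argument \cite{tl}, since it is needed for little Mandelbrot sets
as well. Let $F_c$ be the family of (M1). The Julia set $X$ of $F_a$ is a branched dendrite. Choose $l$
and $k$ such that $F_a^l(a)$ is fixed by $F_a^k$. For $c$ near $a$, this repelling point persists, with a
multiplier $\lambda(c)$. It has an inverse Koenigs coordinate $\Psi_c$, which is univalent on a fixed
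small disk $N$ around $0$ and holomorphic in $c$. So
\[
F_c^k(\Psi_c(t))=\Psi_c(\lambda(c)t)\quad\mbox{whenever }\lambda(c)t\in N .
\]
Write $F_c^l(c)=\Psi_c(w(c))$, with $w(a)=0$. By the transversality theorem of Douady and Hubbard
\cite{dhp,tl} we have $w'(a)\ne0$, and we normalize to $w'(a)=1$. Set $\lambda:=\lambda(a)$. For
$c=a+t\lambda^{-n}$ we have $\lambda(c)^nw(c)\to t$, and thus
\begin{equation}\label{Etan}
F_c^{l+kn}(c)=\Psi_c\bigl(\lambda(c)^nw(c)\bigr)\;\to\;\Psi_a(t),
\end{equation}
locally uniformly for $t\in N$. In particular these iterates are defined. With
$\tilde X:=\Psi_a^{-1}(X)$, this has two consequences.

(i) \emph{Every $t\in\tilde X$ is a limit of points $t_n\in\lambda^n(\partial\M'-a)$.} By density, we may
assume that $\Psi_a(t)$ is a repelling periodic point of $F_a$. Let $z(c)$ be its continuation. By
Hurwitz' theorem there are $t_n\to t$, such that $c_n:=a+t_n\lambda^{-n}$ satisfies
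$F_{c_n}^{l+kn}(c_n)=z(c_n)$. Then $c_n$ is a Misiurewicz point in $\M'$, so it belongs to $\partial\M'$.

(ii) \emph{If $t_n\in\lambda^n(\M'-a)$ converges along a subsequence to $t\in N$, then $t\in\tilde X$.} This
follows from (\ref{Etan}), because the set of pairs $(c,z)$ with a non-escaping $F_c$-orbit of $z$ is closed.

Apply the same construction to $b$ and the copy $\M$ itself, and call the resulting multiplier and
coordinate $\hat\lambda$ and $\hat\Psi$. Choose $m_n$ with
$1\le|\hat\lambda^{m_n}\lambda^{-n}|<|\hat\lambda|$, and set
\[
h_n(t):=\hat\lambda^{m_n}\bigl(h(a+t\lambda^{-n})-b\bigr).
\]
These mappings fix $0$ and are uniformly bi-Lipschitz on their domains. Extend them to uniformly Lipschitz
mappings of $\C$, and let $h_\infty$ be the locally uniform limit of a subsequence. By (i), $h_\infty$ is
bi-Lipschitz on $\tilde X$. By (i) at $a$ and (ii) at $b$, it maps a neighborhood of $0$ in $\tilde X$ into
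$\hat\Psi^{-1}(\K_b)$.

So $\hat\Psi\circ h_\infty\circ\Psi_a^{-1}$ is a bi-Lipschitz embedding of a piece of $X$ into the dendrite
$\K_b$. All arcs are admissible here, and Prop.~\ref{P} shows that $f_a$ is related to $f_b$ or to
$f_{\bar b}$. Both Julia sets contain tripods, so Thm.~\ref{TG} gives $b\in\{a,\bar a\}$. \mybox

\subsection{Images of Branch Points}
A root of a satellite component is the endpoint of four arcs in $\partial\M$. This is the reason for using
five continua in the next lemma.

\begin{lem}[Five Continua]\label{Lfive}
Let $C_1,\dots,C_5\subset\partial\M$ be continua, any two of which meet exactly in the point $b$. If each
$C_i$ contains the boundary of a hyperbolic component $\Omega_i$, then $b$ is a Misiurewicz point.
\end{lem}
\textbf{Proof:} Say that $C_i$ \emph{follows} a hyperbolic component $\Omega$, if it contains an arc of
$\partial\Omega$ ending at $b$. A given component is followed by at most two of the continua, and at most two
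components have $b$ on their boundary. Discarding at most two continua leaves three, say $C_1,C_2,C_3$, no two
of which follow the same component. Apply (M3) to $\Omega_1,\Omega_2,\Omega_3$.

Suppose that one of them, say $\Omega_1$, has the other two in different limbs. By (\ref{Eret}), the continuum
$C_2\cup C_3$ contains an arc of $\partial\Omega_1\subset C_1$, which is impossible.

Suppose that they lie in three different limbs of a fourth component $\Omega$. Then at least two of the three
points $R_\Omega(\Omega_i)$ differ from $R_\Omega(b)$, say those for $i=1,2$. By (\ref{Eret}), both $C_1$ and
$C_2$ contain an arc of $\partial\Omega$ ending at $R_\Omega(b)$. Hence $R_\Omega(b)=b$, and both continua follow
$\Omega$. This was excluded.

So the three components lie in different branches at a Misiurewicz point. That point belongs to each of the
three continua $C_i\cup C_j$. Therefore it belongs to at least two of $C_1,C_2,C_3$, and it equals $b$. \mybox

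\subsection{Proof of Rigidity}
\textbf{Proof of Thm.~\ref{TM}:} 1. and 2. Let $E$ be the domain of $h$. Under either hypothesis,
\begin{equation}\label{Ehyp}
\mbox{the image of each piece of $E$ contains the boundary of a hyperbolic component.}
\end{equation}
For item 1, this is (M4) applied to $\M_2$. For item 2, each piece contains a Jordan curve by (M4). Its image is a
Jordan curve in $\partial\M$, which bounds an interior component because $\M$ is full. This component is
hyperbolic by assumption.

By (M4), $E$ contains a dense set of Misiurewicz points $a$, each with five continua in $E$. By (\ref{Ehyp}), the
images of these continua satisfy the hypotheses of Lemma~\ref{Lfive}. So $h(a)$ is a Misiurewicz point, and
Prop.~\ref{Pgerm} gives $h(a)\in\{a,\bar a\}$. By continuity, $h(c)\in\{c,\bar c\}$ for all $c\in E$.

3. If $a\ne-2$, apply Prop.~\ref{Pgerm} with $\M'=\M$. If $b\ne-2$, apply it to the inverse mapping. In the
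remaining case $a=b$. The converse holds because $\M$ is symmetric about the real axis. \mybox

\begin{rmk}[General Embeddings]
The proof shows that every bi-Lipschitz embedding with the property (\ref{Ehyp}) satisfies
$h(c)\in\{c,\bar c\}$. The hypothesis of item 2 serves only to rule out that boundaries of hyperbolic components
are mapped to boundaries of non-hyperbolic ones. We have not removed it.
\end{rmk}

\section{Homeomorphisms and Homeomorphism Groups}\label{S5}
A homeomorphism between two subsets of the plane maps interior points to interior points, by invariance of
domain. So Thm.~\ref{TM} applies to homeomorphisms between copies, limbs or pieces of $\M$, by restricting them
to the boundary.

Three groups of non-trivial homeomorphisms are defined in \cite[Sect.~5]{j}. The group $\G_a$ consists of
orientation-preserving homeomorphisms of $\M$ that are analytic in the interior. The group $\G_b$ consists of
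orientation-preserving homeomorphisms of $\partial\M$. The group $\G_q$ consists of classes of
orientation-preserving homeomorphisms of $\M$ that agree on $\partial\M$. The elements of all three act on
$\partial\M$, and they preserve the orientation of the boundaries of hyperbolic components.

\begin{cor}[Consequences of Rigidity]
$1.$ Two copies of $\M$ are bi-Lipschitz homeomorphic if and only if they are equal or mirror images. The same
holds for two limbs of the main cardioid.

$2.$ Let $h$ be a homeomorphism between pieces of $\partial\M$ that preserves the orientation of the boundaries of
hyperbolic components. If $h(c)\ne c$, then $h$ is not bi-Lipschitz on any neighborhood of $c$ in $\partial\M$.

$3.$ In each of the groups $\G_a$, $\G_b$ and $\G_q$, only the neutral element is bi-Lipschitz on $\partial\M$.
\end{cor}
\textbf{Proof:} 1. Apply Thm.~\ref{TM}.1 to the boundaries; in the case of limbs, first remove the roots and their
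images and preimages. It follows that the two sets have the same union with their mirror images. Each of them is
connected, and either symmetric or disjoint from its mirror image. This gives the claim.

2. Otherwise $h$ is bi-Lipschitz and has no fixed point on some piece. There it is complex conjugation, by
Thm.~\ref{TM}.1. By (M4) the piece contains the boundary of a hyperbolic component, whose orientation is then
reversed.

3. By item 2, such an element is the identity on $\partial\M$. For $\G_a$ it is then the identity in the interior as
well, by the maximum principle. \mybox

A homeomorphism constructed in \cite[Thm.~1.1]{j} preserves the orientation and moves every point of its domain in
$\M$ except for two. By item 2, it is not bi-Lipschitz on any piece of $\partial\M$ in that domain, although it
satisfies a pointwise Lipschitz estimate at the two fixed points. When the domain does not meet the real axis,
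Thm.~\ref{TM} shows more: its infinitely many fundamental domains, which are mutually homeomorphic, belong to
pairwise different bi-Lipschitz classes.

\end{document}
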